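\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf Continuity of the XY and Heisenberg phase transitions\\ on nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the classical XY and Heisenberg ferromagnets have a continuous phase transition on every nonamenable Cayley graph: the spontaneous magnetization vanishes at the critical temperature, and the plus measure there is invariant under all rotations of the spins. More generally, on every nonamenable unimodular transitive graph, the magnetization and the two-point function are continuous functions of the inverse temperature and external field $(\beta,h)\in[0,\infty)^2$. The proof does not use random currents, reflection positivity, or monotonicity of correlations in the temperature. It combines the Lee--Yang theorem with the mass-transport principle and a way of observing the spins that leaves their conditional law ferromagnetic.
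\end{abstract}

\tableofcontents

\section{Introduction}

A piece of iron loses its magnetization gradually as it is heated to its Curie temperature. The Ising model is the simplest model of this transition, and its spontaneous magnetization is known to vanish at the critical point on $\mathbb Z^d$ (see \cite{ADS} and the references there) and, by a theorem of Hutchcroft \cite{Hut}, on every nonamenable Cayley graph. Atomic magnetic moments are vectors, however, and the natural models of a magnet with continuous symmetry are the \emph{XY model}, whose spins lie on the circle, and the \emph{Heisenberg model}, whose spins lie on the two-dimensional sphere.

Much less is known about the critical points of these two models. The proofs for the Ising model rest on the switching lemma for random currents, which has no known counterpart of comparable strength for vector spins. For the Heisenberg model one cannot even appeal to monotonicity of the correlations in the temperature. In this paper we prove continuity for both models on the whole class of nonamenable graphs considered in \cite{Hut}.

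\begin{theorem}\label{thm:simple}
Let $G$ be a connected, locally finite, transitive, unimodular, nonamenable graph. The XY and Heisenberg models on $G$ each have a continuous phase transition: the critical inverse temperature satisfies $0<\beta_c<\infty$, the spontaneous magnetization vanishes at $\beta_c$, and the plus measure at $\beta_c$ is invariant under all rotations and reflections of the spins.
\end{theorem}

The theorem applies to every Cayley graph of every nonamenable group, and in particular to those of cocompact lattices in hyperbolic space. No perturbative hypothesis is needed, and we do not assume that $G$ can be approximated by finite graphs.

\subsection{Definitions and statement of results}

Throughout, $N\in\{1,2,3\}$, these values giving the Ising, XY and Heisenberg models. A spin is a unit vector $S_x=(S_x^1,\dots,S_x^N)\in\R^N$. We let $\e$ be the last coordinate vector and write
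\[
u_x=S_x\cdot\e,\qquad v_x=S_x-u_x\e,\qquad s_{xy}=S_x\cdot S_y .
\]
A \textbf{ferromagnet} $(J,h)$ on a countable set consists of couplings $J_{xy}=J_{yx}\geq0$ between distinct sites, finitely many of which are nonzero at each site, and fields $h_x\ge0$. For each finite set $\Lambda$ we let $\mu_{\Lambda,J,h}$ be the probability measure under which $S_x=\e$ off $\Lambda$ and the spins in $\Lambda$ have density proportional to
\[
\exp\Big[\sum_{\{x,y\}\cap\Lambda\neq\emptyset}J_{xy}s_{xy}+\sum_{x\in\Lambda}h_xu_x\Big]
\]
with respect to the product of uniform measures. As $\Lambda$ exhausts the sites, these measures converge weakly to the \textbf{plus measure} $\mu^+_{J,h}$; see Section~\ref{sec:plus}.

Let $G=(V,E)$ be an infinite, connected, locally finite, transitive graph with a root vertex $o$. We write $\mu^+_{\beta,h}$ and $\la\cdot\ra^+_{\beta,h}$ for the plus measure with coupling $\beta$ on each edge and field $h$ at each vertex. The \textbf{magnetization}, \textbf{spontaneous magnetization} and \textbf{critical inverse temperature} are
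\[
m(\beta,h)=\la u_o\ra^+_{\beta,h},\qquad m^*(\beta)=m(\beta,0),\qquad \beta_c=\inf\{\beta\geq 0:m^*(\beta)>0\}.
\]
Let $P$ be the transition operator of simple random walk on $G$ and let $\rho$ be its norm on $\ell^2(V)$. By Kesten's theorem, $G$ is \textbf{nonamenable} if and only if $\rho<1$. Unimodularity, which holds for all Cayley graphs, is recalled in Section~\ref{sec:mtp}.

We deduce Theorem~\ref{thm:simple} from the following two results, which hold at all temperatures.

\begin{theorem}\label{thm:twopoint}
Let $G$ be unimodular and $N\in\{1,2,3\}$. For all $x,y\in V$, the two-point function $\la S_x\cdot S_y\ra^+_{\beta,h}$ is continuous in $(\beta,h)\in[0,\infty)^2$. In particular, there is no latent heat at any temperature.
\end{theorem}

\begin{theorem}\label{thm:mag}
Let $G$ be unimodular and nonamenable and let $N\in\{1,2,3\}$. Then $m(\beta,h)$ is continuous in $(\beta,h)\in[0,\infty)^2$, and
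\begin{equation}\label{eq:spectral}
\Big|\sum_{x\in V}P^k(o,x)\la S_o\cdot S_x\ra^+_{\beta,h}-m(\beta,h)^2\Big|\le\rho^k
\qquad\text{for all }k\geq0\text{ and }\beta,h\ge0 .
\end{equation}
\end{theorem}

Thus the critical two-point function decays exponentially along a random walk. For $N=1$ we obtain a new proof of the continuity of the magnetization established in \cite{Hut}, though not of the H\"older estimates proved there.

\subsection{Overview of previous work}

For the Ising model, Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} proved continuity on $\mathbb Z^d$, $d\geq3$, using random currents and the infrared bound. Raoufi \cite{Rao} classified the invariant Gibbs measures on amenable graphs, and Hutchcroft \cite{Hut} treated nonamenable graphs by bounding the finite clusters of a double random current. From \cite{Hut} we take the idea that a spectral gap can stand in for the infrared bound.

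For vector spins, order at low temperature on $\mathbb Z^d$, $d\ge3$, is due to Fr\"ohlich, Simon and Spencer \cite{FSS}. The invariant Gibbs measures of the XY model were described in \cite{BFL} when $m^*=0$, and in \cite{MMP,FP} at temperatures where the free energy is differentiable. These results do not exclude a first-order transition. Indeed, van Enter and Shlosman \cite{vES} found rotation-invariant ferromagnets with a nonlinear interaction that have one. Continuity for the XY model on $\mathbb Z^d$ is recorded as an open problem in \cite{DL}; see also the preprint \cite{Zho}, which approaches the three-dimensional case through a switching lemma. We draw no conclusions here about the magnetization of Euclidean lattices. On trees, where the models can be analysed by recursion, see Pemantle and Steif \cite{PS}. We know of no earlier continuity theorem for $N=2$ or $N=3$ on general nonamenable graphs.

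Two difficulties are specific to this setting. Reflection positivity is unavailable. Moreover, the boundary of a finite set is comparable to its volume, so that the plus measure is not characterized by a variational principle and the usual convexity of the pressure cannot be invoked.

\subsection{Overview of the proof}

Let $\nu$ be a limit of $\mu^+_{\beta_n,\eta_n}$ as $(\beta_n,\eta_n)\to(\beta,0)$. We must compare $\nu$ with $\mu=\mu^+_{\beta,0}$.

First, we show that a sparse or small change of the couplings does not disturb the plus measure, provided that the changed sites carry a field (Proposition~\ref{prop:protect}). When this field is strong, the claim follows from correlation inequalities. The Lee--Yang theorem then extends it to arbitrarily weak fields. Analytic continuation from strong fields goes back at least to Lebowitz and Penrose \cite{LP}; see also \cite{FR}.

Second, we prove the two facts that would follow from the existence of a convex pressure, namely a monotonicity property and a Maxwell relation (Proposition~\ref{prop:thermo}). They allow us to remove the weak field. Combined with the first step, they give $\nu(s_{ab})\le\mu(s_{ab})$ for all $a,b$, with equality for neighbours. The reverse inequality for distant pairs would require antiferromagnetic couplings, which the Lee--Yang theorem does not allow.

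Third, we get around this by making noisy observations of a sparse set of edges. The observations are designed so that the conditional law of the spins is again a ferromagnet, and the inequality above then holds conditionally (Proposition~\ref{prop:compare}). This is enough to propagate equality from neighbours to all pairs by an integration by parts. Conditioning on noisy observations is a familiar device in stochastic localization \cite{EM}, and the integration by parts is a local Ward identity as in \cite{AS}.

Nonamenability is used only at the end, to prove \eqref{eq:spectral}.

\section{Background}

\subsection{Unimodularity and the mass-transport principle}\label{sec:mtp}

Let $\Gamma=\operatorname{Aut}(G)$. The graph $G$ is \textbf{unimodular} if it satisfies the \textbf{mass-transport principle}
\begin{equation}\label{eq:mtp}
\sum_{x\in V}T(o,x)=\sum_{x\in V}T(x,o)
\end{equation}
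for every $T:V^2\to[0,\infty]$ invariant under the diagonal action of $\Gamma$. The identity then also holds for signed invariant $T$ with $\sum_x|T(o,x)|<\infty$. See \cite[Chapter 8]{LyP}. We assume from now on that $G$ is unimodular.

\subsection{Correlation inequalities}

In this subsection $\la\cdot\ra$ denotes expectation for a ferromagnet on a finite set, and $\la F;F_1\ra$ denotes covariance. Freezing a spin to $\e$ amounts to sending its field to infinity, so the inequalities below also apply to the measures $\mu_{\Lambda,J,h}$.

Split the $N$ coordinates into two groups of size at most two, the first containing the $\e$-coordinate and the second possibly empty. Write $S_x=(r_x\omega_x,\bar r_x\bar\omega_x)$ accordingly, where $r_x,\bar r_x\geq0$, $r_x^2+\bar r_x^2=1$, and each of $\omega_x,\bar\omega_x$ lies in $\{\pm1\}$ or in the circle group. We identify $\e$ with $\omega_x=1$. Let $\mathcal P$ be the convex cone generated by products of the functions $r_x$ and real parts of characters of $(\omega_x)$. Define $\mathcal Q$ in the same way from $\bar r$ and $\bar\omega$. We use two splittings:
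\begin{itemize}
\item[(A)] The first group is the $\e$-coordinate alone, so that $r_x=|u_x|$ and $\omega_x=\operatorname{sgn}u_x$.
\item[(B)] For $N\ge2$, the first group consists of the coordinates $1$ and $N$.
\end{itemize}
Apart from the factor $\Xi$, the next lemma is due to Dunlop \cite{Dun} and to Kunz, Pfister and Vuillermot \cite{KPV}. Primes refer to an independent copy of the model.

\begin{lemma}\label{lem:cone}
Let $F_i\in\mathcal P$ and $G_j\in\mathcal Q$, and let $\Xi$ be a product over sites of bounded nonnegative symmetric functions of $(r_x,r_x')$. For every choice of signs,
\[
\E\Big[\Xi\prod_i(F_i\pm F_i')\prod_j(G_j'\pm G_j)\Big]\geq0 .
\]
\end{lemma}

\begin{proof}
The exponent in the density is the sum of an element of $\mathcal P$ and an element of $\mathcal Q$. Expanding the exponential, we may replace the model by independent uniform spins, under which $r$, $\omega$ and $\bar\omega$ are independent. The identity
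\[
2(ff_1\pm f'f_1')=(f+f')(f_1\pm f_1')+(f-f')(f_1\mp f_1')
\]
reduces the claim to products of factors $r_x\pm r_x'$, $\bar r_x'\pm\bar r_x$, $\chi(\omega)\pm\chi(\omega')$ and $\chi(\bar\omega')\pm\chi(\bar\omega)$, with $\chi$ the real part of a character. The integrals over the angles are nonnegative by Ginibre's inequality \cite{Gin}. At each site the radial integrand is $(r-r')^k(\bar r'-\bar r)^l$ times a nonnegative symmetric function. It is antisymmetric if $k+l$ is odd. It is nonnegative if $k+l$ is even, because $r-r'$ and $\bar r'-\bar r$ have the same sign.
\end{proof}

\begin{lemma}\label{lem:ineq}
For all sites $a,b,x,y$, all coordinates $i,j$, and $F\in\{u_a,u_au_b\}$,
\begin{gather}
\la F;u_x\ra\geq0,\qquad \la S^i_xS^i_y\ra\geq0,\label{eq:pos}\\
|\la F;S^j_xS^j_y\ra|\le\la F;u_xu_y\ra,\qquad |\la S^i_aS^i_b;S^j_xS^j_y\ra|\le\la u_au_b;u_xu_y\ra,\label{eq:transverse}\\
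\la u_y\ra\la F;u_xu_y\ra\le\la F;u_x\ra+\la F;u_y\ra,\label{eq:lebowitz}\\
\la u_y\ra\ge h_y/(h_y+3).\label{eq:lower}
\end{gather}
If $N\geq2$ we also have the Ward identity
\begin{equation}\label{eq:ward}
\sum_xh_x\la S^1_xS^1_y\ra=\la u_y\ra .
\end{equation}
\end{lemma}

\begin{proof}
The model is symmetric in the coordinates orthogonal to $\e$. The inequalities \eqref{eq:pos}, and the inequality $\la F;u_xu_y\ra\geq0$, follow from splitting (A).

In splitting (B), the functions $F$ and $u_xu_y\pm S^1_xS^1_y$ belong to $\mathcal P$. This gives the first inequality in \eqref{eq:transverse}, and also the second when $i$ or $j$ equals $N$. The case $i=j=1$ follows by adding two of the four inequalities
$\la u_au_b\pm S^1_aS^1_b;u_xu_y\pm S^1_xS^1_y\ra\ge0$.
When $N=3$ we have $S^2_xS^2_y\in\mathcal Q$, so that $\la u_au_b\pm S^1_aS^1_b;S^2_xS^2_y\ra\le0$. This gives the remaining case.

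For \eqref{eq:lebowitz} we adapt an argument of Lebowitz \cite{Leb}. In splitting (A),
\[
1-u_yu_y'=(1-r_yr_y')+\tfrac12r_yr_y'(\omega_y-\omega_y')^2 ,
\]
so Lemma~\ref{lem:cone} gives $\E[(F-F')(u_x-u_x')(1-u_yu_y')]\geq0$. Expanding, we obtain
\[
\la F;u_x\ra\geq\la u_y\ra\la F;u_xu_y\ra-\la u_xu_y\ra\la F;u_y\ra ,
\]
which implies \eqref{eq:lebowitz}.

The identity \eqref{eq:ward} is obtained by rotating all spins infinitesimally in the plane of the coordinates $1$ and $N$. With \eqref{eq:pos} it gives $h_y\la(S^1_y)^2\ra\le\la u_y\ra$. Given $|u|$ and $v$, the signs of $u$ form an Ising model with field $h_y|u_y|$ at $y$. Griffiths' inequality therefore gives $\la u_y\ra\geq\la|u_y|\tanh(h_y|u_y|)\ra\geq\la u_y^2\ra\tanh h_y$. Since $|S_y|=1$, for $h_y>0$ we get
$1\le\la u_y\ra(\coth h_y+(N-1)/h_y)\le\la u_y\ra(1+3/h_y)$.
\end{proof}

If $0\le g_x\le\min\{h_x,1\}$ for every $x$, then $\la u_y\ra\ge g_y/4$. Applying \eqref{eq:transverse} and \eqref{eq:lebowitz}, with $y$ the endpoint at which $g$ is larger, yields
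\begin{equation}\label{eq:key}
g_xg_y\,|\la u_a;s_{xy}\ra|\le12\big(g_x\la u_a;u_x\ra+g_y\la u_a;u_y\ra\big).
\end{equation}
In words, a change of coupling of either sign can be compensated by a field.

\subsection{The Lee--Yang theorem}

\begin{theorem}[\cite{LY,DN,LS}]\label{thm:LY}
Let $N\in\{1,2,3\}$ and let $J\geq0$ be couplings on a finite set. If the complex numbers $h_x$ all have positive real part, then
$\int\exp[\sum_{\{x,y\}} J_{xy}s_{xy}+\sum_x h_xu_x]\prod_x dS_x\neq0$.
\end{theorem}

For $c>0$, let $\mathcal H_c$ be the set of holomorphic functions $\phi$ on $\{\Re z>-c\}$ with $\Re\phi\geq0$ and $|\phi(0)|\le1$. This set is compact. Hence a sequence in $\mathcal H_c$ that converges on a real interval converges locally uniformly, together with its derivatives. Let $\psi(\zeta)=\int e^{\zeta u}dS$ be the Laplace transform of one uniform spin. For $N=1,2,3$ it equals $\cosh\zeta$, $I_0(\zeta)$ and $\sinh(\zeta)/\zeta$.

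\begin{lemma}\label{lem:herglotz}
Consider a finite ferromagnet, a site $a$, and weights $g\geq0$ with $h\ge cg$. The function $z\mapsto\la u_a\ra_{J,h+zg}$ extends to an element of $\mathcal H_c$. Consequently $c\sum_xg_x\la u_a;u_x\ra\le1$.
\end{lemma}

\begin{proof}
By compactness of $\mathcal H_c$ we may assume that $h_x>cg_x$ for all $x$. For $\Re z>-c$ all the fields then have positive real part, and the function is holomorphic by Theorem~\ref{thm:LY}.

Fix such a $z$. Add a new site with field $\zeta$, coupled only to $a$ and with strength $\epsilon>0$. This multiplies the partition function by $\psi(\zeta)+\epsilon\psi'(\zeta)\la u_a\ra+O(\epsilon^2)$. Now $\psi$ has a simple, purely imaginary zero $\zeta_0$, so the new partition function vanishes at a point $\zeta_0-\epsilon\la u_a\ra+O(\epsilon^2)$. By Theorem~\ref{thm:LY} this point has nonpositive real part, whence $\Re\la u_a\ra\geq0$. The last claim is the Schwarz--Pick inequality at $z=0$.
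\end{proof}

\subsection{The plus measure}\label{sec:plus}

A \textbf{tilt} is a function $W=\exp[\sum K_{xy}s_{xy}+\sum k_xu_x]$ with $K,k\geq0$ finitely supported. For a probability measure $\mu$ we write $\mu_W(F)=\mu(WF)/\mu(W)$. The next lemma says that tilted magnetizations determine the measure.

\begin{lemma}\label{lem:tilt}
Let each $\mu_n$ be a measure of the form $\mu_{\Lambda,J,h}$ or a weak limit of such measures. If $(\mu_n)_W(u_a)$ converges for every tilt $W$ and every site $a$, then $\mu_n$ converges weakly, and its limit is determined by these limits.
\end{lemma}

\begin{proof}
Let $W$ depend on the spins in a finite set $D$ and put $U=\sum_{x\in D}u_x$. For every $H>0$,
\[
\log\mu_n(W)=\log(\mu_n)_{e^{HU}}(W)-\int_0^H\big[(\mu_n)_{We^{tU}}(U)-(\mu_n)_{e^{tU}}(U)\big]dt .
\]
The integral converges as $n\to\infty$. By \eqref{eq:lower}, the first term on the right tends to $\log W(\e,\dots,\e)$ as $H\to\infty$, uniformly in $n$. Thus $\mu_n(W)$ converges to a limit determined as claimed. Each $\mu_n$ is invariant under the group $O(N-1)$ fixing $\e$, and the tilts span an algebra separating the orbits of this group. We conclude by the Stone--Weierstrass theorem.
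\end{proof}

By \eqref{eq:pos}, every tilted magnetization of $\mu_{\Lambda,J,h}$ decreases as $\Lambda$ increases. It follows that $\mu^+_{J,h}$ exists and does not depend on the exhaustion. In particular $\mu^+_{\beta,h}$ is $\Gamma$-invariant. If two ferromagnets differ in finitely many parameters, their plus measures differ by the corresponding local density.

\section{Perturbations of the plus measure}

\subsection{Weak fields protect the plus measure}

\begin{prop}\label{prop:protect}
Let $(J,h)$ and $(J^n,h^n)$, $n\geq1$, be ferromagnets on the same set. Suppose that there are $M\geq1$ and weights $g^n_x\in[0,1]$ such that
\begin{enumerate}
\item[(i)] $g^n\to0$ and $h^n\to h$ pointwise;
\item[(ii)] $|J^n_{xy}-J_{xy}|\le Mg^n_xg^n_y$, and each site lies in at most $M$ pairs on which $J^n\ne J$;
\item[(iii)] $h^n\geq g^n/M$ and $h^n\geq h-Mg^n$.
\end{enumerate}
Then $\mu^+_{J^n,h^n}\to\mu^+_{J,h}$ weakly.
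\end{prop}

The point is that $M$ is arbitrary, so the fields may be much weaker than the changes in the couplings.

\begin{proof}
The hypotheses are preserved when the same tilt is applied to all the ferromagnets. By Lemma~\ref{lem:tilt} it therefore suffices to prove convergence of the expectation of $u_a$ for each site $a$. Let
\[
\phi_n(z)=\mu^+_{J^n,h^n+zg^n}(u_a).
\]
By (iii), Lemma~\ref{lem:herglotz} and compactness, $\phi_n$ extends to an element of $\mathcal H_{1/M}$.

For $z\geq0$ and each finite $\Lambda$ we have $\phi_n(z)\le\mu_{\Lambda,J^n,h^n+zg^n}(u_a)$. The right side converges to $\mu_{\Lambda,J,h}(u_a)$ by (i) and (ii). Hence $\limsup_n\phi_n(z)\le\mu^+_{J,h}(u_a)$.

For the lower bound we work in a finite volume. Starting from $(J,h)$, first raise the field to $h+g^n$, which increases $\la u_a\ra$. Then follow the path
\[
\big(J+t(J^n-J),\;h+g^n+12M^2tg^n\big),\qquad 0\le t\le1 .
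\]
By \eqref{eq:key} and (ii), the derivative of $\la u_a\ra$ along this path is at least
\[
12M^2\sum_xg^n_x\la u_a;u_x\ra-12M\sum_{\{x,y\}:J^n_{xy}\ne J_{xy}}\big(g^n_x\la u_a;u_x\ra+g^n_y\la u_a;u_y\ra\big)\geq0 .
\]
If $z\ge1+M+12M^2$, then by (iii) the field $h^n+zg^n$ is at least the final field of the path. Taking the infinite-volume limit, we get $\phi_n(z)\geq\mu^+_{J,h}(u_a)$ for all such $z$.

Thus $\phi_n$ converges to the constant $\mu^+_{J,h}(u_a)$ on a real half-line, and therefore also at $z=0$.
\end{proof}

Taking $g^n=0$ shows that $\mu^+_{\beta,h}$ is right-continuous in $h$. Taking $g^n=|\beta_n-\beta|^{1/2}+|h_n-h|$ shows that it is weakly continuous at every point $(\beta,h)$ with $h>0$.

\subsection{Thermodynamics without a pressure}

We shall need auxiliary sites. Let $\tilde G$ be a graph of bounded degree on a set $\tilde V\supseteq V$, to which the action of $\Gamma$ extends by automorphisms. Suppose that each site of $\tilde V$ is assigned equivariantly to an \emph{owner} in $V$, that each vertex of $V$ owns itself, and that each owns finitely many sites.

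Let $\eta\in(0,1]$ and $\kappa\in\{\pm1\}$. Consider a random ferromagnet $(J,h)$ with couplings supported on the edges of $\tilde G$, together with random observables
\[
X_x=\kappa\sum_{a\in V:\,ax\in E(\tilde G)}c_{ax}s_{ax},\qquad U_x=\sum_{y\text{ owned by }x}g_yu_y\qquad(x\in V).
\]
We assume that $(J,h,c,g)$ has a $\Gamma$-invariant law, that the coefficients $c_{ax}$ are nonnegative and uniformly bounded, that $h\geq\eta$ on $V$, and that $0\le g\le\min\{1,h/\eta\}$ on $\tilde V$.

Suppose that adding $\lambda\sum_xX_x+z\sum_xU_x$ to the exponent produces a ferromagnet for all $\lambda\in[0,\lambda_0]$ and $z\geq0$. Write $\la\cdot\ra_{\lambda,z}$ for its plus measure and put
\[
\Phi(\lambda,z)=\E\la X_o\ra_{\lambda,z},\qquad\Psi(\lambda,z)=\E\la U_o\ra_{\lambda,z}.
\]

\begin{prop}\label{prop:thermo}
The function $\Phi$ is nondecreasing in $\lambda$, and for all $z\geq0$,
\begin{equation}\label{eq:maxwell}
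\int_0^{\lambda_0}\big[\Phi(\lambda,z)-\Phi(\lambda,0)\big]d\lambda=\int_0^z\big[\Psi(\lambda_0,z')-\Psi(0,z')\big]dz' .
\end{equation}
\end{prop}

The monotonicity is not a formality. On a nonamenable graph a positive definite invariant kernel can have negative row sums, as $\rho I-P$ does. For $N=3$ we also have no sign information on the individual covariances $\la X_o;X_x\ra$.

\begin{proof}
\emph{Step 1: differentiation in infinite volume.}
Fix a realization of the ferromagnet and values of $\lambda$ and $z$. Let $\hat g=\min\{h,\eta\}$, so that $\hat g=\eta$ on $V$ and $\hat g\geq\eta g$ everywhere. Write $\la\cdot\ra_\Lambda$ for the finite-volume measure, and let $\Lambda_R$ be the set of sites owned by vertices within distance $R$ of $o$. We claim that, for each site $a$,
\begin{equation}\label{eq:tails}
\sum_x\hat g_x\la u_a;u_x\ra_\Lambda\le1,\qquad
\lim_{R\to\infty}\ \sup_{\Lambda\supseteq\Lambda_R}\ \sum_{x\notin\Lambda_R}\hat g_x\la u_a;u_x\ra_\Lambda=0 .
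\end{equation}
The first bound is Lemma~\ref{lem:herglotz}. The second sum is $\phi'(0)$, where $\phi(\zeta)\in\mathcal H_1$ is the expectation of $u_a$ after the field $\zeta\hat g$ is added outside $\Lambda_R$. For $\zeta\geq0$ we have $\la u_a\ra_\Lambda\le\phi(\zeta)\le\la u_a\ra_{\Lambda_R}$. So $\phi$ converges to a constant as $R\to\infty$, whatever $\Lambda\supseteq\Lambda_R$ is chosen, and $\phi'(0)\to0$.

By \eqref{eq:transverse}--\eqref{eq:lower}, for $a,b,x,y\in V$ and $w\in\tilde V$,
\begin{align*}
|\la u_w;S^j_xS^j_y\ra_\Lambda|&\le\frac4\eta\big(\la u_w;u_x\ra_\Lambda+\la u_w;u_y\ra_\Lambda\big),\\
|\la S^i_aS^i_b;S^j_xS^j_y\ra_\Lambda|&\le\frac{16}{\eta^2}\sum_{a'\in\{a,b\}}\sum_{x'\in\{x,y\}}\la u_{a'};u_{x'}\ra_\Lambda .
\end{align*}
Hence the three series $\sum_x|\la X_o;X_x\ra_\Lambda|$, $\sum_x|\la X_o;U_x\ra_\Lambda|$ and $\sum_x|\la U_o;X_x\ra_\Lambda|$ are bounded by a deterministic constant. For each realization and each $(\lambda,z)$ their tails are small uniformly in large $\Lambda$. The same is true if $X_o$ and $X_x$ are replaced by the contributions of single coordinates. By dominated convergence, $\Phi$ and $\Psi$ are therefore the integrals of their formal derivatives
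\[
\partial_\lambda\Phi=\E\sum_x\la X_o;X_x\ra_{\lambda,z},\quad
\partial_z\Phi=\E\sum_x\la X_o;U_x\ra_{\lambda,z},\quad
\partial_\lambda\Psi=\E\sum_x\la U_o;X_x\ra_{\lambda,z}.
\]
The last two are equal by \eqref{eq:mtp}, and integrating over $[0,\lambda_0]\times[0,z]$ gives \eqref{eq:maxwell}. It remains to show that the first is nonnegative, and for this we may replace $X$ by $\kappa X$.

\emph{Step 2: a monotone representation.}
Write $\kappa X_x=A_x+B_x$, where $A_x=\sum_ac_{ax}u_au_x$ and $B_x=\sum_ac_{ax}v_a\cdot v_x$. We use splitting (A). Under $\la\cdot\ra_\Lambda$ and given $r=|u|$, the signs $\omega$ form an Ising model with couplings $J_{xy}r_xr_y$. The directions $\bar\omega$ form an independent Ising or XY model with couplings $J_{xy}\bar r_x\bar r_y$. The law of $r$ has a density $w_\Lambda$ with respect to a product measure, proportional to the product of the two partition functions. Let $\bar A^\Lambda_x(r)$ and $\bar B^\Lambda_x(r)$ be the conditional expectations of $A_x$ and $B_x$.

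The Griffiths and Ginibre inequalities for the two conditional models have the following consequences; compare \cite{CC}.
\begin{enumerate}
\item[(a)] The conditional covariances of $A_o$ with $A_x$, and of $B_o$ with $B_x$, are nonnegative.
\item[(b)] The functions $\bar A^\Lambda_x$ and $-\bar B^\Lambda_x$ are nondecreasing in $r$. They are nonincreasing in $\Lambda$ when $r$ is extended by $1$ off $\Lambda$.
\item[(c)] The function $\log w_\Lambda$ is supermodular. Indeed, the logarithms of the two partition functions have nonnegative mixed derivatives in $r$ and in $\bar r$ respectively, and $\bar r_x$ is a decreasing function of $r_x$.
\item[(d)] If $\Lambda\subseteq\Lambda'$, then $w_\Lambda(r)/w_{\Lambda'}(r,1)$ is nondecreasing in $r$. Indeed, it is proportional to the Ising probability that all signs in $\Lambda'\setminus\Lambda$ are positive.
\end{enumerate}
By Holley's inequality in the form given in \cite{Pre}, (c) and (d) imply the following. If $\Lambda\subseteq\Lambda'$, then the law of $r$ under $\la\cdot\ra_\Lambda$, conditioned on its values at some sites, stochastically dominates its law under $\la\cdot\ra_{\Lambda'}$ conditioned on smaller values at these sites and on any values at sites outside $\Lambda$.

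Let $(\ell_k)$ and $(\xi_k)$, $k\in\tilde V$, be independent uniform variables on $[0,1]$. Sample $r^\Lambda$ one site at a time in the order of the labels $\ell_k$, taking $r^\Lambda_k$ to be the $\xi_k$-quantile of its conditional law given the earlier values. By induction along this order, $r^\Lambda$ is nondecreasing in $\xi$ and nonincreasing in $\Lambda$. By (b), the monotone limits
\[
f_x=\lim_\Lambda\bar A^\Lambda_x(r^\Lambda),\qquad f_x^*=-\lim_\Lambda\bar B^\Lambda_x(r^\Lambda)
\]
exist and do not depend on the exhaustion. They are therefore equivariant. They are also bounded, and nondecreasing in $\xi$. Representations of this kind were introduced in \cite{HJL}.

Write $\Cov$ for covariance with respect to $\xi$ alone. The law of total covariance and (a) give
\begin{equation}\label{eq:totalcov}
\la X_o;X_x\ra_{\lambda,z}\geq\Cov(f_o-f^*_o,\,f_x-f^*_x).
\end{equation}
In the same way $\Cov(f_o,f_x)\le\la A_o;A_x\ra$ and $\Cov(f^*_o,f^*_x)\le\la B_o;B_x\ra$, while $\Cov(f_o,f^*_x)=-\la A_o;B_x\ra$ and $\Cov(f^*_o,f_x)=-\la B_o;A_x\ra$.

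\emph{Step 3: a sum of squares.}
For a bounded function $F$ of $\xi$, let $F=\sum_IF_I$ be its Hoeffding decomposition, indexed by the finite sets $I\subset\tilde V$. Define the positive semidefinite forms
\[
\mathcal E_k(F,F^*)=\sum_{I\ni k}\frac{\E_\xi[F_IF^*_I]}{|I|},\qquad\text{so that}\qquad\Cov(F,F^*)=\sum_{k\in\tilde V}\mathcal E_k(F,F^*).
\]
Let $\xi^t$ be obtained from $\xi$ by resampling each coordinate other than $k$ independently with probability $1-t$. Then $\mathcal E_k(F,F^*)$ is the integral over $t\in[0,1]$ of the expected covariance of $F(\xi)$ and $F^*(\xi^t)$ in the variable $\xi_k$ alone; compare \cite{Cha}. By Chebyshev's association inequality, $\mathcal E_k(F,F^*)\geq0$ when both functions are nondecreasing. For $y\in V$ let $\mathcal D_y$ be the sum of $\mathcal E_k$ over the sites $k$ owned by $y$.

Let $F,F^*\in\{f,f^*\}$. All terms below are nonnegative, so \eqref{eq:mtp} and monotone convergence give
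\[
\E\sum_x\Cov(F_o,F^*_x)=\E\sum_{x,y}\mathcal D_y(F_o,F^*_x)=\E\sum_{x,y}\mathcal D_o(F_y,F^*_x)=\lim_{R\to\infty}\E\,\mathcal D_o(F^{[R]},F^{*[R]}),
\]
where $F^{[R]}$ is the sum of $F_x$ over the ball of radius $R$ around $o$. These four quantities are finite by Steps 1 and 2. Combining them with \eqref{eq:totalcov}, we obtain
\[
\E\sum_x\la X_o;X_x\ra_{\lambda,z}\geq\lim_{R\to\infty}\E\,\mathcal D_o\big(f^{[R]}-f^{*[R]},f^{[R]}-f^{*[R]}\big)\geq0 .\qedhere
\]
\end{proof}

\section{Analysis of the XY and Heisenberg models}

\subsection{Observations that preserve ferromagnetism}

Fix $\tau_0>0$. Let $\mathsf B$ be a standard Brownian motion in $\R^N$ started at $0$, let $\tau$ be the minimum of $\tau_0$ and the time at which $\mathsf B$ hits the unit sphere, and let $R=|\mathsf B_\tau|$. Write $\pi$ for the law of $Y=(\tau,R)$. Its support is compact and contains $\{\tau_0\}\times[0,1]$. For $H\in\R^N$ put
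\[
L_Y(H)=e^{-\tau|H|^2/2}\,\psi(R|H|)=\int\exp\Big[R\,S\cdot H-\frac\tau2|H|^2\Big]dS .
\]
The direction of $\mathsf B_\tau$ is uniform given $Y$. Optional stopping of the exponential martingale therefore gives
\begin{equation}\label{eq:unity}
\int L_Y(H)\,\pi(dY)=1\qquad\text{for every }H\in\R^N .
\end{equation}

To \textbf{observe} an edge $bc$ in a model with field $\eta$, we set $H=S_b+S_c+\eta\e$ and draw $Y$ from the law $L_Y(H)\pi(dY)$. Conditioning on $Y$ multiplies the density of the spins by $L_Y(H)$. Since $\frac12|H|^2=s_{bc}+\eta(u_b+u_c)+\text{const}$, this has three effects:
\begin{itemize}
\item the coupling on $bc$ decreases by $\tau$;
\item the fields at $b$ and $c$ decrease by $\tau\eta$;
\item an auxiliary spin is added, which has field $R\eta$ and is coupled to $b$ and to $c$ with strength $R$.
\end{itemize}
For small $\tau_0$ the conditioned model is thus again a ferromagnet, with bounded parameters.

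\subsection{A conditional comparison}

In this subsection and the next we fix $\beta>0$ and a sequence $(\beta_n,\eta_n)\to(\beta,0)$ with $\eta_n>0$, such that $\mu_n=\mu^+_{\beta_n,\eta_n}$ converges weakly to some $\nu$. We put $\mu=\mu^+_{\beta,0}$. Both $\mu$ and $\nu$ are $\Gamma$-invariant Gibbs measures for the parameters $(\beta,0)$.

\begin{prop}\label{prop:compare}
Let $a,b,c\in V$ with $a\neq b$ and $b\sim c$. There is $\tau_0>0$ such that, with $L_Y=L_Y(S_b+S_c)$,
\[
\frac{\nu(L_Ys_{ab})}{\nu(L_Y)}\le\frac{\mu(L_Ys_{ab})}{\mu(L_Y)}\qquad\text{for every $Y$ in the support of }\pi .
\]
If $a=c$, then equality holds.
\end{prop}

\begin{proof}
Let $\mathcal T$ be the $\Gamma$-orbit of the triple $(a,b,c)$, and write its elements as $t=(a_t,b_t,c_t)$. Let $M_0$ be the number of triples containing $o$, and $n_0\geq1$ the number with $b_t=o$. Take $\tau_0=\min\{\beta,1\}/(4M_0)$ and
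\[
p_n=|\beta_n-\beta|^{1/2}+1/n .
\]
We assume that $n$ is large enough that $\beta_n\ge\beta/2$ and $p_n,\eta_n\le1$. Let $\tilde V=V\sqcup\mathcal T$, with $t$ owned by $b_t$. Let $\tilde G$ consist of the edges of $G$ and the pairs $a_tb_t$, $tb_t$ and $tc_t$ for $t\in\mathcal T$.

\emph{Step 1: the conditioned model.}
Sample the spins from $\mu_n$. Independently, declare each triple \emph{active} with probability $p_n$. For each active $t$, observe the edge $b_tc_t$, independently given the spins, and call the result $Y_t=(\tau_t,R_t)$. These data define an invariant random ferromagnet $(J,h)$ on $\tilde V$, with exponent
\[
\beta_n\sum_{xy\in E}s_{xy}+\eta_n\sum_{x\in V}u_x+\sum_{t\text{ active}}\Big[R_tS_t\cdot H_t-\frac{\tau_t}2|H_t|^2\Big],\qquad H_t=S_{b_t}+S_{c_t}+\eta_n\e .
\]
Its couplings on $E$ are at least $\beta/4$, and its fields on $V$ are at least $3\eta_n/4$.

We claim that the conditional law of $(S_x)_{x\in V}$, given the active set and all the observations, is the marginal of $\mu^+_{J,h}$. Condition first on the active set and on the observations owned by vertices within distance $k$ of $o$. By Bayes' formula, the conditional law is then the marginal of the plus measure of the ferromagnet $(J^k,h^k)$ in which only these observations are inserted. Each remaining active site $t$ is decoupled in this ferromagnet, so we may give it the field $R_t\eta_n$. Then $h^k\geq h$. Let $g^k$ equal $1$ at $b_t$ and $c_t$ and $R_t$ at $t$ for each remaining active triple, and let it vanish elsewhere. Proposition~\ref{prop:protect} applies, with $M$ depending on $\eta_n$, and gives $\mu^+_{J^k,h^k}\to\mu^+_{J,h}$. The claim follows by martingale convergence.

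\emph{Step 2: the perturbation.}
Fix a measurable function $\gamma$ of $Y$ with values in $[0,1]$. Let $\kappa=1$, or let $\kappa$ be either sign if $a=c$. Define
\[
X_x=\kappa\sum_{t\text{ active},\,b_t=x}\gamma(Y_t)\,s_{a_tb_t}.
\]
Put $g_x=1$ at each vertex of an active triple and $g_x=p_n$ at the other vertices of $V$. Put $g_t=R_t$ for active $t$ and $g_t=0$ for inactive $t$.

For $\lambda_0\le\tau_0$ the hypotheses of Proposition~\ref{prop:thermo} hold with $\eta=\eta_n/2$. We have $|\Psi|\le(1+2M_0)p_n$. The monotonicity of $\Phi$ and \eqref{eq:maxwell} therefore give
\begin{equation}\label{eq:main}
\Phi(0,0)\le\frac1{\lambda_0}\int_0^{\lambda_0}\Phi(\lambda,z)\,d\lambda+\frac{2(1+2M_0)p_nz}{\lambda_0}
\qquad\text{for every }z\in(0,1].
\end{equation}
We divide by $n_0p_n$ and let $n\to\infty$, keeping $\lambda_0$ and $z$ fixed. By Step 1 and invariance,
\begin{equation}\label{eq:left}
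\frac{\Phi(0,0)}{n_0p_n}=\kappa\int\gamma(Y)\,\mu_n\big(L_Y(S_b+S_c+\eta_n\e)\,s_{ab}\big)\,\pi(dY)\longrightarrow\kappa\int\gamma(Y)\,\nu(L_Ys_{ab})\,\pi(dY).
\end{equation}

\emph{Step 3: the model with field $z>0$.}
Condition on $t_0=(a,b,c)$ being active. The density of $Y_{t_0}$ with respect to $\pi$ converges uniformly to $\nu(L_Y)$. Since $p_n\to0$, there are distances $k_n\to\infty$ such that, with probability tending to one, no other active triple comes within distance $k_n$ of $b$.

On this event, consider the ferromagnet $(J^n,h^n)$ obtained from the $(\lambda,z)$-perturbed model by declaring $t_0$ inactive, and let $g^n$ be its weights as defined in Step 2. We compare it with the model at $(\beta,0)$, extended to $\tilde V$ by decoupled spins, and check the hypotheses of Proposition~\ref{prop:protect}.
\begin{itemize}
\item Both $g^n$ and $h^n$ tend to zero pointwise.
\item The change $\beta_n-\beta$ on an edge $xy$ of $G$ has size at most $p_n^2\le g^n_xg^n_y$. Every other change of a coupling within $V$ is bounded and occurs on a pair with $g^n_x=g^n_y=1$. The couplings of an active site $t$ equal $R_t=g^n_tg^n_{b_t}=g^n_tg^n_{c_t}$.
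\item We have $h^n\geq zg^n$.
\end{itemize}
The proposition thus applies with $M$ depending only on $z$ and $\tilde G$, and the marginal of $\mu^+_{J^n,h^n}$ on $V$ converges to $\mu$. This holds along every sequence of configurations in our event and every sequence of values of $\lambda$, so the convergence is uniform over both.

Reinstating $t_0$ and integrating out its spin multiplies this marginal by $L_{Y_{t_0}}\exp[O(\lambda+z+\eta_n)]$. The functions $L_Y$ form a compact family of positive continuous functions. Hence, uniformly on our event,
\[
\la s_{ab}\ra_{\lambda,z}=\frac{\mu(L_{Y_{t_0}}s_{ab})}{\mu(L_{Y_{t_0}})}+O(\lambda+z)+o(1).
\]
Averaging, and using invariance to treat the $n_0$ triples owned by $o$, we find that
\begin{equation}\label{eq:right}
\frac{\Phi(\lambda,z)}{n_0p_n}=\kappa\int\gamma(Y)\,\nu(L_Y)\frac{\mu(L_Ys_{ab})}{\mu(L_Y)}\,\pi(dY)+O(\lambda+z)+o(1),
\end{equation}
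uniformly in $\lambda\in[0,\lambda_0]$.

Insert \eqref{eq:left} and \eqref{eq:right} into \eqref{eq:main} and let $n\to\infty$. Then take $z=\lambda_0^2$ and let $\lambda_0\to0$. We obtain
\[
\kappa\int\gamma(Y)\Big[\nu(L_Y)\frac{\mu(L_Ys_{ab})}{\mu(L_Y)}-\nu(L_Ys_{ab})\Big]\pi(dY)\geq0 .
\]
Since $\gamma$ is arbitrary and the bracket is continuous in $Y$, the proposition follows.
\end{proof}

\subsection{Continuity of the two-point function}

Write $\Delta=\mu-\nu$. For an edge $bc$ put $q=1+s_{bc}\in[0,2]$. Then $|S_b+S_c|^2=2q$, and
\begin{equation}\label{eq:series}
L_{(\tau_0,R)}=e^{-\tau_0q}\sum_{k\geq0}d_kR^{2k}q^k
\end{equation}
for constants $d_k>0$ depending only on $N$.

\begin{lemma}\label{lem:edge}
For each edge $bc$, the variable $s_{bc}$ has the same law under $\mu$ and $\nu$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:compare} with $a=c$. For either measure, let $\alpha_k$ be the $k$th moment of $q$ after tilting by $e^{-\tau_0q}$. The proposition and \eqref{eq:series} show that
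\[
\frac{\sum_kd_kR^{2k}\alpha_{k+1}}{\sum_kd_kR^{2k}\alpha_k},\qquad R\in[0,1],
\]
is the same function for both measures. Its Taylor coefficients determine $\alpha_1,\alpha_2,\dots$ recursively from $\alpha_0=1$. The tilted laws of the bounded variable $q$ therefore agree, and so do the original laws.
\end{proof}

\begin{lemma}\label{lem:mixed}
We have $\Delta(s_{ab})\geq0$ for all $a,b\in V$. If $a\neq b$ and $\Delta(s_{ab})=0$, then $\Delta(s_{ab}s_{bc})=0$ for every $c\sim b$.
\end{lemma}

\begin{proof}
We may suppose that $a\ne b$. Fix $c\sim b$. Lemma~\ref{lem:edge} gives $\nu(L_Y)=\mu(L_Y)$, so Proposition~\ref{prop:compare} says that $\Delta(L_Ys_{ab})\geq0$ on the support of $\pi$. By \eqref{eq:unity},
\[
\Delta(s_{ab})=\int\Delta(L_Ys_{ab})\,\pi(dY)\geq0 .
\]
If the integral vanishes, then its continuous integrand vanishes on the support of $\pi$. By \eqref{eq:series}, $\Delta(e^{-\tau_0q}q^ks_{ab})=0$ for every $k\geq0$. The Weierstrass approximation theorem now gives $\Delta(f(q)s_{ab})=0$ for every continuous $f$.
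\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twopoint}]
Continuity at points with $h>0$ was noted after Proposition~\ref{prop:protect}. Continuity at $(0,0)$ holds because the conditional law of finitely many spins given the rest converges uniformly to the uniform law.

Consider now a sequence converging to $(\beta,0)$ with $\beta>0$. By right-continuity in $h$, we may assume that its fields are positive. By compactness, it then suffices to show that $\Delta(s_{ab})=0$ for all $a,b$, for each subsequential limit $\nu$ as above.

For $a\neq b$, every Gibbs measure at $(\beta,0)$ satisfies
\begin{equation}\label{eq:sd}
\beta\sum_{c\sim b}\la s_{ac}-s_{ab}s_{bc}\ra=(N-1)\la s_{ab}\ra .
\end{equation}
For $N=1$ both sides vanish. For $N\geq2$, condition on all spins other than $S_b$, which then has density proportional to $e^{S_b\cdot H}$ with $H=\beta\sum_{c\sim b}S_c$. The spherical Laplacian of $S\mapsto S_a\cdot S$ is $-(N-1)S_a\cdot S$. The inner product of the spherical gradients of $S_a\cdot S$ and $H\cdot S$ is $S_a\cdot H-(S_a\cdot S)(H\cdot S)$. Integration by parts gives \eqref{eq:sd}.

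Fix $a$. If $b\sim a$, then $\Delta(s_{ab})=0$ by Lemma~\ref{lem:edge}. Suppose that $b\neq a$ and $\Delta(s_{ab})=0$. Lemma~\ref{lem:mixed} and \eqref{eq:sd} give
\[
\sum_{c\sim b}\Delta(s_{ac})=\sum_{c\sim b}\Delta(s_{ab}s_{bc})+\frac{N-1}\beta\Delta(s_{ab})=0 .
\]
Each term on the left is nonnegative by Lemma~\ref{lem:mixed}, so each is zero. Induction on the distance from $a$ completes the proof.
\end{proof}

\subsection{Continuity of the magnetization}

\begin{proof}[Proof of Theorem~\ref{thm:mag}]
Let $h>0$ and put
\[
C(x,y)=\la s_{xy}\ra^+_{\beta,h}-m(\beta,h)^2=\sum_{i=1}^N\la S^i_x;S^i_y\ra^+_{\beta,h}.
\]
This kernel is symmetric, positive semidefinite and $\Gamma$-invariant, and its entries are nonnegative by \eqref{eq:pos}. By Lemma~\ref{lem:herglotz}, \eqref{eq:ward} and Fatou's lemma, its row sums are at most $N/h$. It therefore defines a bounded positive operator on $\ell^2(V)$, whose square root is also $\Gamma$-invariant.

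For a bounded $\Gamma$-invariant operator $A$ put $\Tr A=A(o,o)$. Then $\Tr AB=\Tr BA$ by \eqref{eq:mtp}, the sums converging absolutely by the Cauchy--Schwarz inequality. Hence
\[
|\Tr P^kC|=|\Tr C^{1/2}P^kC^{1/2}|\le\rho^k\Tr C\le\rho^k .
\]
This is \eqref{eq:spectral} for $h>0$, and the case $h=0$ follows by right-continuity. As $\rho<1$, Theorem~\ref{thm:twopoint} and \eqref{eq:spectral} exhibit $m^2$ as a uniform limit of continuous functions on $[0,\infty)^2$. Since $m\geq0$, it too is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
We have $\beta_c>0$ by Dobrushin's uniqueness theorem \cite[Chapter 8]{Geo}. To see that $\beta_c<\infty$, let $d$ be the degree of $G$ and put $E(\beta,h)=\frac1d\sum_{x\sim o}\la s_{ox}\ra^+_{\beta,h}$. Fix $0<h<\min\{1,H\}$. Apply Proposition~\ref{prop:thermo} to the deterministic ferromagnet with zero couplings and field $h$, taking $X_x=\frac12\sum_{y\sim x}s_{xy}$ and $U_x=u_x$. It shows that $E(\cdot,h)$ is nondecreasing and that
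\[
\frac d2\int_0^\beta\big[E(\beta',H)-E(\beta',h)\big]d\beta'\le H .
\]
Since $1-s_{xy}\le2(1-u_x)+2(1-u_y)$, the bound \eqref{eq:lower} gives $E(\beta',H)\geq1-12/H$. Taking $H=\sqrt\beta$, we find that $E(\beta,h)\ge1-14/\sqrt\beta$. Letting $h\to0$ and using \eqref{eq:spectral} with $k=1$,
\[
m^*(\beta)^2\geq1-\rho-14/\sqrt\beta ,
\]
which is positive for large $\beta$.

The function $m^*$ vanishes on $[0,\beta_c)$, so $m^*(\beta_c)=0$ by Theorem~\ref{thm:mag}.

Finally, let $\mathbf n$ be a unit vector with $\mathbf n\cdot\e\geq0$, and consider the finite-volume measure $\mu_\Lambda$ at $(\beta_c,0)$. Given the moduli $|\mathbf n\cdot S_x|$ and the components orthogonal to $\mathbf n$, the signs $\sigma_x$ of $\mathbf n\cdot S_x$ form an Ising ferromagnet with nonnegative fields. In such a model the random-cluster representation gives $0\le\la\sigma_D\ra\le\sum_{x\in D}\la\sigma_x\ra$ for every set $D$ of odd size.

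Let $F$ be a monomial in the coordinates of the spins in an orthonormal basis containing $\mathbf n$, of odd total degree in the $\mathbf n$-coordinates. Let $D$ be the set of sites whose $\mathbf n$-coordinate occurs to an odd power. Then
\[
|\mu_\Lambda(F)|\le\sum_{x\in D}\mu_\Lambda(\mathbf n\cdot S_x)=(\mathbf n\cdot\e)\sum_{x\in D}\mu_\Lambda(u_x)\longrightarrow0
\]
as $\Lambda\uparrow V$. Thus $\mu^+_{\beta_c,0}$ is invariant under the reflection in $\mathbf n^\perp$. These reflections generate $O(N)$.
\end{proof}

\section{Closing remarks and open problems}

\subsection{Critical exponents and uniqueness}

Our proof uses compactness and gives no rate at which $m^*$ vanishes. It shows that all constant boundary conditions give the same measure at $\beta_c$, but does not address arbitrary boundary conditions. In these two respects our conclusions for $N=2,3$ are weaker than those of \cite{Hut} for $N=1$. We also do not prove that the susceptibility is finite for all $\beta<\beta_c$, nor, when $N=3$, that $m^*$ is positive for all $\beta>\beta_c$. Theorem~\ref{thm:mag} does show that $m^*$ tends to zero at every boundary point of the ordered phase.

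\begin{problem}
Prove that the XY and Heisenberg transitions on nonamenable transitive graphs are sharp and have mean-field exponents.
\end{problem}

\subsection{Other graphs and other spins}

Unimodularity is used in Proposition~\ref{prop:thermo} and in the trace estimate \eqref{eq:spectral}, while Proposition~\ref{prop:protect} needs no symmetry at all. The restriction $N\le3$ enters through Theorem~\ref{thm:LY} and through splitting (A), in which the coordinates orthogonal to $\e$ must be parametrized by an abelian group.

\begin{problem}
Extend Theorem~\ref{thm:mag} to nonunimodular transitive graphs, and to all $N\geq4$.
\end{problem}

\end{document}
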